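# Optimal VC density and cuttings over the p-adic numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $N$ members of a semialgebraic or subanalytic family in $\mathbb Q_p^n$ realize $O(N^n)$ membership patterns. This is optimal, and settles a question of Aschenbrenner, Dolich, Haskell, Macpherson and Starchenko, whose exponent was $2n-1$. We also obtain optimal cuttings in every dimension. The same argument proves the Szemerédi–Trotter theorem over every valued field with finite residue field, including $\mathbb F_q(t)$.

## 1. Introduction

Let $\varphi(x;y)$ be a formula over a structure $K$, with $|x|=n$, and let $B$ be a set of $N$ parameters. Two points have the same *type* over $B$ if they lie in the same sets $\varphi(K^n;b)$, $b\in B$. The *VC codensity* of $\varphi$ is the infimum of the $d$ for which there are $O(N^d)$ types. It is the VC density of the formula with $x$ and $y$ exchanged. We say that $b$ *crosses* $X\subseteq K^n$ if $\varphi(x;b)$ takes both truth values on $X$.

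### Previous results

- The codensity is at most $n$ in weakly o-minimal theories [ADHMS] and in algebraically closed valued fields [BP].
- For $\mathbb Q_p$ and its subanalytic expansion, [ADHMS, Theorem 1.2 and the following paragraph] gives $2n-1$ and leaves open whether this is optimal. Bobkov [Bo] obtained $n$ for Leenknegt's additive reduct.
- Anderson [An] constructed distal cell decompositions of exponent $3n-2$ for $\mathbb Q_p$, and of exponent $n$ for the additive reduct. By [CGS], these give cuttings with the same exponents.
- Over valued fields with finite residue field, Bays and Martin [BM] proved a power saving for incidences. For $M$ points and $N$ lines, Tartarotti [Ta] obtained $O_q(M^{8/9}N^{5/9}+M+N)$. Lewko's Szemerédi–Trotter theorem for arbitrary fields [Lew] has an extra term $MN/p$, so it gives no power saving in fixed characteristic $p$.

### New results

We treat two settings together. "Definable" allows parameters.

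**(A)** $K$ is a $P$-minimal field with definable Skolem functions. Examples are the finite extensions of $\mathbb Q_p$ with their semialgebraic or subanalytic structure. Every definable $K$-valued function $f(x;y)$ is called *admissible*.

**(B)** $K$ is any valued field with finite residue field $\mathbb F_q$. A definable function $f(x;y)$ is *admissible* if it is affine in $x$ for each $y$.

A formula is *admissible* if it is equivalent to a Boolean combination of conditions $v(f)<v(g)$ with $f,g$ admissible. In (A) every formula is admissible, by using indicator functions. In (B) linear equations are admissible, since $v(0)=\infty$.

Given a finite set $\Psi$ of formulas, a *$\Psi$-cell over $B$* is a set $\psi(K^n;b_1,\dots,b_k)$ with $\psi\in\Psi$ and $b_i\in B$.

**Theorem 1.** *In either setting, let $\varphi(x;y)$ be admissible, with $|x|=n\ge1$. There are a constant $C$ and a finite set $\Psi$ such that, for every $B$ of size $N\ge1$:*

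*(a) $K^n$ is covered by at most $CN^n$ $\Psi$-cells over $B$, none crossed by any $b\in B$. In particular, there are at most $CN^n$ types over $B$.*

*(b) For every $r\ge1$, $K^n$ is covered by at most $Cr^n$ $\Psi$-cells over $B$, each crossed by at most $N/r$ members of $B$.*

For infinite $K$ both exponents are optimal. Indeed, take the $N=na$ axis-parallel hyperplanes of a grid with $a^n$ points. The grid points have distinct types, and a set crossed by at most $N/r$ of the hyperplanes contains at most $(1+N/r)^n$ grid points.

**Theorem 2.** *Let $\varphi(x;y)$ be admissible both in $x$ and in $y$, with $|x|=n\ge2$ and $|y|=m\ge2$. If the bipartite graph it defines between $M$ points of $K^n$ and $N$ points of $K^m$ contains no $K_{k,k}$, then its number of edges is*
$$O_{\varphi,k}\Big(M^{\frac{m(n-1)}{nm-1}}N^{\frac{n(m-1)}{nm-1}}+M+N\Big).$$
*In particular, over any valued field with residue field $\mathbb F_q$, $M$ points and $N$ lines in the plane have $O_q(M^{2/3}N^{2/3}+M+N)$ incidences.*

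These are the exponents of the real semialgebraic bound in [FPSSZ], with no $\varepsilon$ loss.

**Theorem 3.** *In the field $\mathbb Q_p$, every formula $\varphi(x;y)$ has a distal cell decomposition of exponent $|x|$.*

The definition is recalled in Section 7. We do not treat general $P$-minimal fields without Skolem functions, and we do not track the dependence of constants on $q$.

### Method

Our one-variable step resembles Leenknegt's cell decomposition for weak $p$-adic structures [Le, Lemma 1.4 and Theorem 2.1]. She intersects two cells without introducing new centers, using only valuations and finitely many leading digits of differences. This needs neither henselianity nor characteristic zero.

We handle $N$ moving centers $c_i(x)$ at once. A branch point of the tree they span is specified by two centers, which suggests a cost of $N^2$ per variable. We order the centers randomly and specify a branch point by one center and its nearest predecessor. Clarkson–Shor sampling [CS] then reduces the cost to $N$. To make this work, the induction carries a stronger statement: on each cell, the functions involved have only boundedly many leading terms, up to constant factors.

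## 2. Parallel functions

A *precision* $\mu$ is a nonnegative integer in (A), where a uniformizer $\pi$ has valuation $1$. In (B) the only precision is $\mu=0$.

Write $a\approx_\mu b$ if $a=ub$ with $v(u-1)>\mu$. This equivalence relation respects products, and
$$v(b)>v(a)+\mu\quad\Longrightarrow\quad a+b\approx_\mu a.\tag{1}$$
Functions $f,g:X\to K$ are *$\mu$-parallel* if there is a constant $\lambda\in K^\times$ with $f(x)\approx_\mu\lambda g(x)$ for all $x\in X$. This is again an equivalence relation. Parallel functions have the same zeros, and their valuations differ by a constant.

**Lemma 4.** *Suppose that on $X$ the functions $f_i$ are pairwise parallel, and likewise the $g_i$, and likewise the $f_i-g_i$. Then there are at most three distinct sets $S_i=\{x\in X:v(f_i(x))<v(g_i(x))\}$.*

*Proof.* On the common zero set of the $g_i$, all the $S_i$ agree. Remove this set and put $u_i=f_i/g_i$. There are functions $U,W$ and constants $\alpha_i,\beta_i$ with
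$$v(u_i)=U-\alpha_i,\qquad v(u_i-1)=W-\beta_i.$$
Thus the sets $S_i=\{U<\alpha_i\}$ are nested. If there are four of them, we may assume $\emptyset\ne S_1\subsetneq S_2\subsetneq S_3$, so $\alpha_1<\alpha_2<\alpha_3$.

At a point of $S_1$ we have $v(u_i)=v(u_i-1)<0$ for $i=1,3$. Hence $\alpha_1-\beta_1=\alpha_3-\beta_3$. At a point of $S_3\setminus S_2$ we have $v(u_3)=v(u_3-1)$, and therefore $v(u_1)=v(u_1-1)$. But there $U\ge\alpha_2>\alpha_1$, so $v(u_1)>0=v(u_1-1)$, a contradiction. ∎

## 3. Configuration systems

Fix a finite family of parameters $(b_i)_{i\in I}$. Implied constants and finite sets of formulas may depend on $K$ and on the functions, formulas and precision under consideration. They never depend on $I$ or the $b_i$.

A *configuration* $\sigma$ consists of a *region* $X_\sigma\subseteq K^n$, a *defining set* $D_\sigma\subseteq I$ and a *conflict set* $C_\sigma\subseteq I$. The indices outside $C_\sigma$ are its *survivors*. It is *active* for $R\subseteq I$ if
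$$D_\sigma\subseteq R\quad\text{and}\quad C_\sigma\cap R=\emptyset.$$
We always discard configurations with $X_\sigma=\emptyset$ or $D_\sigma\cap C_\sigma\ne\emptyset$. Given a collection of configurations, $T(R)$ denotes those active for $R$.

A *system of exponent $d$* is a random finite collection of configurations with these properties:

- **(S1)** Always $|D_\sigma|=O(1)$, and $X_\sigma$ is defined by one of a fixed finite set of formulas, with parameters $b_i$, $i\in D_\sigma$.
- **(S2)** For every $R\subseteq I$, the regions of $T(R)$ always cover $K^n$.
- **(S3)** For every $R\subseteq I$, $\ \mathbb E|T(R)|=O((1+|R|)^d)$.

The system *$\mu$-prepares* $f(x;y)$ if, on each region $X_\sigma$, the functions $f(\cdot\,;b_i)$ of the survivors fall into $O(1)$ $\mu$-parallel classes. It *freezes* a formula $\theta(x;y)$ if $\theta(x;b_i)$ has constant truth value on $X_\sigma$ for each $\sigma$ and each survivor $i$.

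**Proposition 5.** *For every $n\ge0$, every precision $\mu$ and every finite list of admissible functions $f(x;y)$ with $|x|=n$, there is a system of exponent $n$ that $\mu$-prepares the list.*

We prove this in Sections 4 and 5. Two operations preserve (S1)–(S3), preparation and freezing.

**Splitting.** Partition each region into $O(1)$ pieces, uniformly definable over its defining set.

**Selection.** Let $P$ be a linearly ordered set of survivors of $\sigma$. Replace $\sigma$ by the configurations
$$\big(X_\sigma,\ D_\sigma\cup\{r\},\ C_\sigma\cup\{i\in P:i\text{ precedes }r\}\big),\qquad r\in P,$$
together with $(X_\sigma,D_\sigma,C_\sigma\cup P)$. If $\sigma$ is active for $R$, exactly one replacement is active, determined by the first element of $P\cap R$ or its absence. If $\sigma$ is inactive, none is. So $|T(R)|$ does not change.

We will select from $O(1)$ disjoint sets $P$ at a time. Afterwards, each such set that still contains a survivor has a selected element.

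Suppose $P$ indexes a $\mu$-parallel class of functions $a_i\approx_\mu\lambda_i a$. To *select a leader* is to select from $P$ ordered by decreasing $v(\lambda_i)$, with ties broken arbitrarily. If $r$ is the leader, every remaining survivor $i\in P$ satisfies, on the region,
$$a_i\approx_\mu\kappa_i a_r\quad\text{for a constant $\kappa_i$ with }v(\kappa_i)\le0.\tag{2}$$

**Lemma 6.** *(i) If the survivors of each $\sigma$ give only $O(1)$ distinct sets $X_\sigma\cap\theta(K^n;b_i)$, then the system can be refined to freeze $\theta$.*

*(ii) If Proposition 5 holds in dimension $n$, its system can also be required to freeze any finite list of admissible formulas.*

*Proof.* For (i), group the survivors by the set they give. Select from each group, and split the region according to the selected sets. For (ii), add $f$, $g$ and $f-g$ to the list for each condition $v(f)<v(g)$ involved. Then apply Lemma 4 and (i). ∎

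The next lemma is the standard moment estimate of [CS] and [CF].

**Lemma 7.** *Suppose a random collection satisfies (S1) and (S3). Let $R\subseteq I$ and $0<\xi\le1$. Form $R_\xi$ by keeping each element of $R$ with probability $\xi$, independently of the other elements and of the collection. For each fixed $e\ge0$,*
$$\mathbb E\sum_{\sigma\in T(R_\xi)}(1+\xi|C_\sigma\cap R|)^e=O\big((1+\xi|R|)^d\big).\tag{3}$$
*Consequently, uniformly in $\xi$,*
$$\mathbb E\sum_{\sigma\in T(R_\xi)}(1+|C_\sigma\cap R|)^d=O\big((1+|R|)^d\big).\tag{4}$$

*Proof.* Condition on the collection. Suppose $D_\sigma\subseteq R$, and put $c=|C_\sigma\cap R|$. The probability that $\sigma$ is active is
$$\xi^{|D_\sigma|}(1-\xi)^c\le 2^{|D_\sigma|}\exp(-\xi c/2)\,(\xi/2)^{|D_\sigma|}(1-\xi/2)^c.$$
The function $(1+z)^e\exp(-z/2)$ is bounded for $z\ge0$. So the left side of (3) is $O(\mathbb E|T(R_{\xi/2})|)$. Now (3) follows from (S3) and the moments of the binomial distribution.

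For (4), take $e=d$ and use $\frac{1+c}{1+\xi c}\le\frac{1+|R|}{1+\xi|R|}$. ∎

## 4. Adding one variable

**Lemma 8.** *Assume Proposition 5 in dimension $d$. Take finitely many admissible functions $c(x;y)$ and $h(x;y)$, with $|x|=d$, and a precision $\mu$. There is a system of exponent $d+1$ on $K^d\times K$ that $\mu$-prepares all the functions $t-c(x;y)$ and $h(x;y)$.*

*Proof.* It suffices to treat a single function $c$. Given $c^1,\dots,c^k$, use $\sum_s z_sc^s(x;y)$ on the index set $I\times\{1,\dots,k\}$, where $(i,s)$ has parameter $b_i$ together with the $s$th unit vector. Then project defining and conflict sets to $I$. Activity for $R$ corresponds exactly to activity for $R\times\{1,\dots,k\}$.

Write $c_i=c(x;b_i)$. When an index $j$ is fixed, put
$$w=t-c_j,\qquad a_i=c_i-c_j,\qquad\text{so that}\quad t-c_i=w-a_i.$$
The function $a_i$ is admissible with parameter $(b_i,b_j)$. Every auxiliary system on $K^d$ below is also chosen to prepare the functions $h$, so we need only discuss $t-c_i$.

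Choose independent uniform *times* $\tau_i\in(0,1)$, independent of all auxiliary systems, and put $I_j=\{i:\tau_i<\tau_j\}$. Include the configuration $(K^{d+1},\emptyset,I)$, which is active only for $R=\emptyset$. For each $j\in I$ we now construct leaf, edge and node configurations.

**Step 1: leaves.** Take a system of exponent $d$ that $\mu$-prepares the $a_i$ and freezes the conditions $a_i=0$. Select a leader from each parallel class of nonzero surviving $a_i$. Add $j$ to the defining set, and replace the region $X$ by
$$\{(x,t):x\in X,\ \ v(a_r)+\mu<v(w)\text{ for all leaders }r\}.\tag{L}$$
By (1) and (2), each survivor satisfies either $t-c_i=w$ throughout this region or $t-c_i\approx_\mu-a_i$ throughout it. This gives $O(1)$ parallel classes.

**Step 2: finding a nearest center.** Define the *color* of $u\in K$ to be $*$ if $v(u)<-2\mu$, and otherwise its class in the finite group
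$$\{v\ge-2\mu\}/\{v>2\mu\}.$$
The color depends only on the $\approx_{4\mu}$-class of $u$, and it determines whether $v(u)\ge0$.

Take a system of exponent $d$ on $I$ that $4\mu$-prepares the $a_i$, and select a leader from each parallel class. For each resulting configuration and each of its leaders $l$, restrict the region to
$$a_l\ne0,\qquad v(a_r)\le v(a_l)\ \text{ for all leaders }r.$$
Split this set by recording, for each leader $r$, either that $v(a_r/a_l)<-2\mu$ or else the $\approx_{4\mu}$-class of $a_r/a_l$. There are $O(1)$ possibilities, since in the second case $-2\mu\le v(a_r/a_l)\le0$.

Call the resulting collection $\Sigma_j$. It satisfies (S1) and (S3), and each $\sigma\in\Sigma_j$ has a distinguished index $l\in D_\sigma$. It has two further properties.

- **(P1)** For each survivor $i$, the color of $a_i/a_l$ is constant on $X_\sigma$.
- **(P2)** If $R'\subseteq I$ is nonempty and $\rho=\max_{i\in R'}v(a_i(x))$ is finite, then some $\sigma\in\Sigma_j$ active for $R'$ has $x\in X_\sigma$ and $v(a_l(x))=\rho$.

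For (P1), use (2) to write $a_i/a_l\approx_{4\mu}\kappa_i a_r/a_l$ with $v(\kappa_i)\le0$. If $v(a_r/a_l)<-2\mu$, the color is $*$. Otherwise the $\approx_{4\mu}$-class is constant.

For (P2), take a configuration containing $x$ and active for $R'$ just after the selection. Its leaders belong to $R'$, and all members of $R'$ survive. By (2), a leader attains the maximum.

**Step 3: restoring the later indices.** For each $\sigma\in\Sigma_j$, take a system of exponent $d$ *on the index set $C_\sigma$* that $\mu$-prepares the $a_i$ and freezes the conditions
$$v(a_i-\lambda a_l)>v(a_l)+2\mu.$$
Here $\lambda$ runs over representatives of the colors other than $*$. These conditions are admissible with parameter $(b_i,b_j,b_l)$, and on $X_\sigma$ they determine the color of $a_i/a_l$.

If $D_\sigma\subseteq I_j$, combine $\sigma$ with each configuration $\eta$ of this system to form
$$X=X_\sigma\cap X_\eta,\qquad D=\{j\}\cup D_\sigma\cup D_\eta,\qquad C=(C_\sigma\cap I_j)\cup C_\eta.$$
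This *combined configuration* is active for $R$ exactly when
$$j\in R,\qquad \sigma\text{ is active for }R\cap I_j,\qquad \eta\text{ is active for }R\cap C_\sigma.\tag{5}$$
Each of its survivors is a survivor of $\sigma$ or lies in $C_\sigma\setminus C_\eta$. So on $X$ the surviving $a_i$ fall into $O(1)$ $\mu$-parallel classes, and each has a constant color $a_i/a_l$. We call this the color of $i$.

Fix $R\ni j$ and condition on $\tau_j=\xi$. Then $R\cap I_j$ is distributed as $(R\setminus\{j\})_\xi$. By (5) and (S3), the expected number of active combined configurations for $j$ is
$$O\Big(\mathbb E\sum_{\substack{\sigma\in\Sigma_j\\ \text{active for }R\cap I_j}}(1+|C_\sigma\cap R|)^d\Big)=O\big((1+|R|)^d\big).\tag{6}$$
The last step is (4) applied to $R\setminus\{j\}$. Restoring $j$ changes each summand by a factor of at most $2^d$. The bound is uniform in $\xi$, so it also holds unconditionally.

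**Step 4: edges and nodes.** We use each combined configuration in two ways.

*Edges.* Call a survivor *inner* if $v(a_i)\ge v(a_l)$ on $X$, and *outer* if $v(a_i)<v(a_l)$ on $X$. Its color determines which holds. Select a leader from each parallel class of outer survivors, and take the region
$$\{(x,t):x\in X,\ \ v(w)+\mu<v(a_l),\ \ v(a_r)+\mu<v(w)\text{ for these leaders }r\}.\tag{E}$$
By (1) and (2), $t-c_i\approx_\mu w$ for inner survivors and $t-c_i\approx_\mu-a_i$ for outer survivors.

*Nodes.* Start again from the combined configuration. For each color other than $*$, select from the survivors of that color. Take the region
$$\{(x,t):x\in X,\ \ v(w)\ge v(a_l)-\mu,\ \ v(t-c_r)\le v(a_l)+\mu\text{ for these selected }r\}.\tag{N}$$
A survivor of color $*$ has $v(a_i)+\mu<v(w)$, so $t-c_i\approx_\mu-a_i$. Any other survivor $i$ shares its color with a selected $r$. Then
$$v(c_i-c_r)>v(a_l)+2\mu\ge v(t-c_r)+\mu,$$
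so $t-c_i\approx_\mu t-c_r$.

Thus all leaf, edge and node configurations have $O(1)$ parallel classes, and they satisfy (S1). Only indices $j\in R$ contribute to $T(R)$. By Step 1 and (6), each contributes $O((1+|R|)^d)$ in expectation. This proves (S3) with exponent $d+1$.

**Step 5: covering.** Fix $R\ne\emptyset$ and a point $(x,t)$. Choose $k\in R$ maximizing $\delta=v(t-c_k)$, and put
$$J=\{i\in R:c_i\ne c_k,\ \ v(c_i-c_k)+\mu\ge\delta\}.$$
If $J=\emptyset$, the point lies in an active leaf region with $j=k$, because the leaders of an active configuration belong to $R$.

Otherwise $\delta$ is finite. Put
$$\rho=\min_{i\in J}v(c_i-c_k)\ge\delta-\mu,\qquad S=\{i\in R:v(c_i-c_k)\ge\rho\}.$$
The equivalence relation $v(c_i-c_{i'})>\rho$ has at least two classes on $S$. Let $i_0$ be the earliest member of $S$, and let $j$ be the earliest member of $S$ outside the class of $i_0$. Then $v(c_{i_0}-c_j)=\rho$, and $j$ is earliest in its own class. Hence
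$$\max_{i\in R\cap I_j}v(c_i-c_j)=\rho.$$
By (P2), (5) and (S2) for the systems of Step 3, some active combined configuration for $j$ contains $x$ and has $v(a_l(x))=\rho$. It gives one active edge configuration and one active node configuration, whose selected indices lie in $R$.

Suppose $\rho>\delta+\mu$. Then $v(w)=\delta$, so $v(w)+\mu<v(a_l)$. An outer index $r\in R$ lies outside $S$, so $r\notin J$ and $c_r\ne c_k$. Therefore $v(a_r)=v(c_r-c_k)<\delta-\mu$, and the point satisfies (E).

Suppose instead $\rho\le\delta+\mu$. Then $v(w)\ge\min(\delta,\rho)\ge\rho-\mu$. Also $v(t-c_r)\le\delta\le\rho+\mu$ for every $r\in R$. So the point satisfies (N).

This proves (S2). ∎

## 5. Proof of Proposition 5

We use induction on $n$. For $n=0$ take the single configuration $(K^0,\emptyset,\emptyset)$. There are at most two parallel classes, zero and nonzero. Now assume the result in dimension $d$, and consider functions $f(x,t;y)$ with $|x|=d$.

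**Setting (B).** Write $f=\alpha(y)t+h(x;y)$. Put $c=-h/\alpha$ where $\alpha\ne0$, and $c=0$ elsewhere. Each instance of $f$ is a nonzero constant multiple of $t-c$ or equals $h$. Lemma 8 applies.

**Setting (A).** Let $\mathrm{ac}_m:K^\times\to(\mathcal O/\pi^m)^\times$ be the definable angular component homomorphism [Le, Lemma 1.3], extended by $\mathrm{ac}_m(0)=0$. The group
$$Q_{e,m}=\{a\in K^\times:v(a)\equiv0\bmod e,\ \mathrm{ac}_m(a)=1\}$$
has finite index in $K^\times$ and contains $1+\pi^m\mathcal O$.

We use the following cell preparation theorem. It is due to Denef [De] in the semialgebraic case and Cluckers [Cl] in the subanalytic case. The general case is [CD, Theorem D], building on [DH].

> Let $f(z,t)$ be a definable function. Its domain is a finite disjoint union of cells
> $$\{(z,t):z\in S,\ \ v(\alpha(z))\mathbin{\square_1}v(t-c(z))\mathbin{\square_2}v(\beta(z)),\ \ t-c(z)\in\lambda Q_{e,m}\},$$
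> on each of which
> $$e\,v(f(z,t))=v(h(z))+k\,v(t-c(z)).\tag{7}$$
> Here $S,\alpha,\beta,c,h$ are definable, $\lambda\in K$, $k\in\mathbb Z$, and each $\square$ is $<$ or no condition. The last term of (7) is omitted if $\lambda=0$.

For each $f$ in the list, apply this with $z=(x,y)$ on each of the finitely many fibers of $\mathrm{ac}_{\mu+1}\circ f$. Extend the functions $\alpha,\beta,c,h$ by zero outside $S$. Choose a precision $\nu$ at least as large as every $m$ that occurs. By Lemma 8, a system of exponent $d+1$ $\nu$-prepares the following functions for all these cells simultaneously:
$$t-c,\quad t-c-\alpha,\quad t-c-\beta,\quad \alpha,\quad\beta,\quad h,\quad\mathbf 1_S.$$

On a region, each condition in the definition of a cell gives only $O(1)$ distinct sets as $i$ ranges over the survivors:

- For $z\in S$, parallel indicator functions have the same support.
- For the two inequalities, apply Lemma 4.
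- For the coset condition, suppose $t-c_i\approx_\nu\kappa_i(t-c_{i_0})$. Within this parallel class, the set depends only on the coset $\kappa_iQ_{e,m}$.

By Lemma 6(i), we may therefore freeze membership in every cell.

Fix $f$ and a region. For each survivor $i$, the region now lies in the fiber at $b_i$ of one cell for $f$. Group the survivors by this cell and by the parallel classes of its functions $h$ and $t-c$. There are $O(1)$ groups.

Within a group, either all instances of $f$ vanish identically or none vanishes anywhere on the region. In the second case the ratio of two instances has constant valuation by (7), and its $\mathrm{ac}_{\mu+1}$ equals $1$. The instances are therefore $\mu$-parallel. ∎

## 6. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** Index $B$ by $I$. Proposition 5 and Lemma 6 give a system of exponent $n$ that freezes $\varphi$. Only indices in $C_\sigma$ can cross $X_\sigma$. For (a), take an outcome in which $|T(I)|$ is at most its expectation.

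For (b) we use two rounds of sampling, as in [CF].

*Claim.* For $J\subseteq I$ and $s\ge1$, the space $K^n$ is covered by $O(s^{2n})$ regions $X_\eta$ with $|C_\eta\cap J|\le|J|/s$.

Let $L$ be a large constant. If $|J|\le Ls^2$, use $T(J)$. Otherwise sample $J$ at rate $\xi=Ls^2/|J|$. A configuration violating the bound has $\xi|C_\eta\cap J|>Ls$. By (3) with $e=2n$, the expected number of active violating configurations is
$$O\big((Ls^2)^n/(Ls)^{2n}\big)=O(L^{-n}).$$
Fix $L$ so that this is below $1/3$. The expected number of all active configurations is then $O(s^{2n})$. Markov's inequality proves the claim.

If $r\ge N$, part (a) gives (b). Otherwise put $\xi=r/N$ and $s_\sigma=1+\xi|C_\sigma|$. By (3), some outcome satisfies
$$\sum_{\sigma\in T(I_\xi)}s_\sigma^{2n}=O(r^n).$$
For each such $\sigma$, apply the claim with $J=C_\sigma$ and $s=s_\sigma$, and intersect the resulting regions with $X_\sigma$. These $O(r^n)$ intersections are uniformly definable and cover $K^n$. Each is crossed by at most $|C_\sigma|/s_\sigma\le N/r$ indices. ∎

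**Proof of Theorem 2.** This is the usual deduction from cuttings (compare [CGS]). We use [FPSSZ, Theorem 2.1]:

> Suppose a bipartite graph on $P\times B$ is $K_{k,k}$-free, and the neighborhoods of the vertices of $B$ have $O(z^m)$ traces on every $z$-element subset of $P$. Then it has $O(|P||B|^{1-1/m}+|B|)$ edges.

By Theorem 1(a), this applies to our graph and its induced subgraphs. It also applies with the sides exchanged and $n$ in place of $m$. If $M>N^n$, the exchanged bound is $O(M)$. So assume $M\le N^n$.

Put $\alpha=\frac{m(n-1)}{nm-1}$, $\beta=\frac{n(m-1)}{nm-1}$ and
$$r=c\,(M^m/N)^{1/(nm-1)},$$
where $c>0$ is a constant with $kCc^n\le1$. Since $M\le N^n$, we have $r^n\le c^nM$. If $r<1$, then $M=O(N^{1/m})$ and the quoted bound is $O(N)$.

If $r\ge1$, some cell from Theorem 1(b) contains $M'\ge M/(Cr^n)\ge k$ of the points. Fewer than $k$ of the $N$ sets contain this cell, and at most $N/r$ cross it. So these $M'$ points meet
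$$O\big(M'+M'(N/r)^{1-1/m}+N/r\big)$$
edges. One of them has degree
$$O\big(1+(N/r)^{1-1/m}+Nr^{n-1}/M\big)=O(1+M^{\alpha-1}N^\beta).$$
Delete it and repeat, recomputing $r$, until $r<1$. As $\alpha>0$, the total is $O(M^\alpha N^\beta+M+N)$.

For lines, use $x_2=y_1x_1+y_2$, with $n=m=k=2$. Vertical lines add at most $M$ incidences. In setting (B), all constants in the construction depend on $K$ only through $q$. ∎

## 7. Proof of Theorem 3

A *distal cell decomposition* [CGS, An] is given by finitely many pairs of parameter-free formulas $\psi(x;\bar y)$ and $\theta_\psi(y;\bar y)$. For finite nonempty $B$, let $\mathcal T(B)$ consist of the sets $\psi(K^n;\bar b)$ for which $\bar b$ is a tuple from $B$ and no $b\in B$ satisfies $\theta_\psi(b;\bar b)$. These sets must cover $K^n$ and be crossed by no member of $B$. The decomposition has *exponent $n$* if $|\mathcal T(B)|=O(|B|^n)$.

This definition leaves no room for random choices. We therefore define canonical cells, modeled on the initial matroids of tropical linear spaces [Sp], and use Proposition 5 only to count them.

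**The cells.** Let $K=\mathbb Q_p$. By Macintyre's quantifier elimination [Ma], the truth of $\varphi(x;b)$ depends only on the *power classes* of finitely many values $F(x;b)$, with $F\in\mathbb Z[x,y]$. A power class is $\{0\}$ or a coset of $(K^\times)^e$, for a fixed $e$. Choose $m\ge1$ with $1+p^m\mathbb Z_p\subseteq(K^\times)^e$.

Let $V$ be the space of polynomials in $x$ of degree at most the largest degree of the $F$. Let $\mathcal F$ consist of the monomials of $V$ and the $F(\cdot\,;b)$, $b\in B$. For a point $x$, define:

- $Z_x$, the span of the members of $\mathcal F$ that vanish at $x$;
- $\Lambda_x\subset V/Z_x$, the $\mathbb Z_p$-lattice generated by the vectors $f/f(x)$, for $f\in\mathcal F\setminus Z_x$.

Write $x\sim_Bx'$ if each $f\in\mathcal F$ has the same power class at both points, and these generators satisfy the same linear relations in $\Lambda_x/p^m\Lambda_x$ as in $\Lambda_{x'}/p^m\Lambda_{x'}$. The cells will be the $\sim_B$-classes. They cover $K^n$ and are not crossed.

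Call $G\subseteq\mathcal F\setminus Z_x$ *good at $x$* if the vectors $g/g(x)$, $g\in G$, form a basis of $\Lambda_x$. Good sets exist by Nakayama's lemma. For $f\in\mathcal F\setminus Z_x$, write $f\equiv\sum_g\lambda_{fg}g\pmod{Z_x}$. The coordinates of $f/f(x)$ are
$$u_{fg}(x)=\lambda_{fg}\,g(x)/f(x)\in\mathbb Z_p.$$
By Nakayama's lemma again, if $G$ is good at $x$, then
$$x'\sim_Bx\iff\text{the power classes agree and all }u_{fg}(x')\equiv u_{fg}(x)\pmod{p^m}.\tag{8}$$

**Counting.** By Proposition 5 and Lemma 6, we can cover $K^n$ by $O(|B|^n)$ regions on which all power classes are constant and $\mathcal F$ has $O(1)$ $m$-parallel classes. It suffices to show that such a region meets $O(1)$ cells. On it, $Z_x=Z$ is constant.

The good sets at $x$ are the bases $G\subseteq\mathcal F$ of $V/Z$ that minimize
$$v(\det G)-\sum_{g\in G}v(g(x)).$$
For two bases with the same multiset of parallel classes, these quantities differ by a constant. Hence some list of $O(1)$ bases contains a good set for every point of the region.

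Fix $G$ in this list, $g\in G$, and a parallel class of $\mathcal F\setminus Z$. As $f$ runs over this class, the nonzero functions $u_{fg}$ are $m$-parallel. Wherever $G$ is good, the residue modulo $p^m$ of one with least valuation determines the residues of all the others. So $O(1)$ residues determine all the data in (8), as required.

**Bounded definitions.** Fix $x$, its cell $\Delta$, and a good set $G$. For $f\in\mathcal F\setminus Z_x$ we have $\sum_gu_{fg}(x)=1$, so $u_{fg_f}(x)$ is a unit for some $g_f\in G$.

Consider points $x'$ where $Z_x$ vanishes and each $g\in G$ has the same power class as at $x$. Put
$$w_{fg}(x')=\frac{\lambda_{fg}\,g(x')}{\lambda_{fg_f}\,g_f(x')}.$$
At such points $f=\lambda_{fg_f}g_f\sum_gw_{fg}$, and $\sum_gw_{fg}(x)$ is a unit. It follows that the conditions on $f$ in (8), including its power class, are equivalent to
$$w_{fg}(x')\equiv w_{fg}(x)\pmod{p^m}\qquad(g\in G).$$
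Each nontrivial congruence confines a ratio of two members of $G$ to a ball around its value at $x$. For each ordered pair in $G$, keep one $f$ giving the smallest such ball.

A set $B_0\subseteq B$ of size $O(1)$ supplies these polynomials, the set $G$, and a basis of $Z_x$. Then $\Delta$ is a $\sim_{B_0}$-class. Moreover, $B_0$ and $B$ give the same $Z_{x'}$ and $\Lambda_{x'}$ at every $x'\in\Delta$.

**The formulas.** By (8), the classes over sets $B_0$ of bounded size are defined by finitely many parameter-free formulas $\psi$. These specify the power classes, a good set and the residues. For such a class $\Delta$, let $\theta_\psi(b;B_0)$ say that adjoining $b$ to $B_0$ changes $Z_x$, $\Lambda_x$ or the class of $x$, for some $x\in\Delta$. This is first-order by (8). We also make $\theta_\psi$ true when $\psi$ defines the empty set.

We have just shown that every $\sim_B$-class belongs to $\mathcal T(B)$. Conversely, suppose $B_0\subseteq B$ and no $b\in B$ satisfies $\theta_\psi(b;B_0)$. For $x\in\Delta$, the sets $B_0$ and $B$ then give the same $Z_x$ and $\Lambda_x$. By (8), the $\sim_B$-class of $x$ is the intersection of its $\sim_{B_0\cup\{b\}}$-classes over $b\in B$, which is $\Delta$. So $\mathcal T(B)$ is exactly the set of $\sim_B$-classes. ∎
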